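\documentclass{article}
\usepackage{amsmath,amssymb}
\def\ni{\noindent}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\G{\mathcal{G}}
\def\End{\mathop{\rm End}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}
\def\cl{\mathop{\rm cl}\nolimits}
\def\ph{\varphi}

\begin{document}

\begin{center}
{\sc \large Isogenous Jacobians of large genus and finite projective planes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$, and $H$ a maximal isotropic subgroup of $J(C)[n]$. When the principally polarized variety $J(C)/H$ is the Jacobian of a curve $C'$, we call the quotient map $\ph:J(C)\to J(C')$ an {\it $n$-isogeny}. Equivalently, $\ph^\dagger\ph=n$ and $\ph\ph^\dagger=n$, where $\ph^\dagger$ is the dual map.

For $g\le 3$ such isogenies abound, and the case $n=2$ gives the constructions of Gauss, of Richelot and of Donagi and Livn\'e [4]. For $g\ge4$ they are exceptional. No other Jacobian is isogenous to $J(C)$ if $C$ is very general [1], very general in a subvariety of codimension less than $(g-4)/3$ [7], or very general of given gonality [9]. Exceptions do occur in arbitrarily large genus: Mestre [8] found $2$-isogenies between hyperelliptic Jacobians depending on $g+1$ parameters, and Smith [12] found non-hyperelliptic families. These results do not say which curves are the exceptions.

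\medskip

We answer this question for $n=2$, and obtain a sharp restriction for other $n$, when $C$ has an indecomposable map to $\P^1$ whose degree is small compared with $g$. The curve $C$ need not be general, and nothing is assumed about $C'$. The answer involves the following constructions, which are checked in 2.1.

\medskip

\ni
$(P_n)$ Let $f:C\to\P^1$ have degree $n^2+n+1$, and suppose that its monodromy preserves a structure of projective plane of order $n$ on a general fibre. The lines of these planes form a second cover $C'\to\P^1$, and incidence induces an $n$-isogeny.

\medskip

\ni
$(H_m)$, for $m=2$ or $3$. Let $C$ be hyperelliptic of genus $g\geq 4$, with branch set $W\subset\P^1$. Let $h:\P^1\to\P^1$ be a map of degree $m$ having exactly $g+m-2$ fibres which contain exactly two points of $W$. The divisors of degree $m$ on $C$ which lift a fibre of $h$ form a curve; let $C'$ be the normalization of a component of it. Incidence induces a $2$-isogeny, whose kernel is generated by the differences of the Weierstrass points paired by $h$.

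\medskip

A map of curves is {\it indecomposable} if it is not the composite of two maps of degree $>1$. The precise statements are as follows.

\medskip

\ni
{\sc Theorem 1.-} {\it There is an absolute, effectively computable constant $c$ with the following property. Let $f:C\to\P^1$ be indecomposable of degree $k\geq 2$, with $g\ge k^c$, and let $\ph:J(C)\to J(C')$ be an $n$-isogeny. Suppose either that $n$ is prime, or that $\End J(C)=\Z$ and $C'\not\simeq C$. Then
$$k\le n^2+n+1,$$
with equality if and only if $\pm\ph$ is obtained from $f$ by $(P_n)$.

For every prime power $n$, equality occurs in arbitrarily large genus, with $\End J(C)=\Z$ and $C'\not\simeq C$.}

\medskip

\ni
{\sc Theorem 2.-} {\it Let $f:C\to\P^1$ be indecomposable of degree $k\geq 2$, with $g\ge k^c$. Up to sign, the $2$-isogenies from $J(C)$ to a Jacobian are exactly the following:

\smallskip
a) for $k=2$, those given by $(H_2)$ and $(H_3)$;

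b) for $k=4$, the duals of those given by $(H_3)$;

c) for $k=7$, those given by $(P_2)$.

\smallskip
\ni
There are none for any other $k$.

For $g$ large, the curves $C$ to which $(H_2)$, $(H_3)$ and $(P_2)$ apply form subsets of the moduli space of dimension $g+1$, $g+2$ and $g+3$ respectively. Each of the last two has a component of that dimension whose very general member satisfies $\End J(C)=\Z$.}

\bigskip

{\sc Remarks.-} 1) Construction $(H_2)$ is that of [8], together with its degenerate cases. For hyperelliptic curves of large genus, Theorem 2 therefore settles the question with which [8] begins: the quotient $J(C)/H$, for $H\subset J(C)[2]$, is a Jacobian if and only if $H$ comes from a map $h$ as above. It is a hyperelliptic Jacobian if and only if $h$ has degree $2$.

2) By the Castelnuovo--Severi inequality, $k$ is the gonality of $C$. Conversely, a map of minimal degree is indecomposable if that degree is prime, or if $J(C)$ is simple. We thus obtain a gap: if a simple Jacobian is $\ell$-isogenous to a Jacobian, with $\ell$ prime, then the gonality of the curve is either at most $\ell^2+\ell+1$ or greater than $g^{1/c}$.

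3) For arbitrary $n$ and $g\geq(nk)^c$, we also prove that the gonality $k'$ of $C'$ divides $nk$, and that $k$ divides $nk'$.

4) The constructions are classical in principle; the point of the theorems is the converse. $(H_2)$ and $(H_3)$ are forms of the bigonal construction and of Recillas's trigonal construction [10], used in genus $2$ and $3$ in [4] and [11]. $(P_n)$ is a case of the method of Gassmann and Sunada [13], and some of the families of [12] are of this type. In the proof, the curve $\{x-x':f(x)=f(x')\}$ is borrowed from Kouvidakis [5] and Lazarsfeld [6], and the count in 2.4 adapts Deza's argument on equidistant codes [3].

5) We have not computed $c$, and the value given by the proof is large. We prove nothing when both curves have large gonality, nor when neither has an indecomposable map of minimal degree.

\section{Proof}

Fix an algebraic closure $\Omega$ of $\C(\tau)$, and let $\G={\rm Aut}(\Omega/\C)$. For a curve $C$, put $C^\circ=C(\Omega)\setminus C(\C)$. The group $\G$ is transitive on $C^\circ$, and the fixed field of the stabilizer of $x$ is $\C(x)$. The orbits of $\G$ on $C^\circ\times C'^\circ$ correspond to the irreducible curves of $C\times C'$ other than the fibres.

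Finitely many $\Omega$-points can always be viewed as morphisms from a single curve $B$. We divide degrees on $B$ by the degree of $\tau:B\to\P^1$, which makes them independent of $B$. Ratios of degrees are invariant under $\G$. For $x,x'\in C^\circ$, let $x\cdot x'$ be the degree of the pull-back of the diagonal $\Delta$ by $(x,x')$. If $x\ne x'$, it is the length of the scheme where $x$ and $x'$ agree.

On the $\Q$-vector space $E(C)=J(C)(\Omega)/J(C)(\C)$, the formula $\|z\|^2=\deg z^*\Theta$ defines a positive definite quadratic form. An $n$-isogeny multiplies it by $n$. A divisor $D$ over $\Omega$ has a class $[D]\in E(C)$, obtained by subtracting any constant divisor of the same degree. The difference map $C\times C\to J(C)$ pulls $\Theta$ back to the numerical class $(g-1)(F_1+F_2)+\Delta$, where $F_1,F_2$ are the fibres. Hence
$$\|[x]\|^2=g\deg x,\qquad 2\langle [x],[x']\rangle=\deg x+\deg x'-x\cdot x'.\eqno(1)$$

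Let $f:C\to\P^1$ have degree $k$, and let $F$ be the class of its fibres. For $q\in(\P^1)^\circ$, the fibre $X_q=f^{-1}(q)$ consists of $k$ points of degree $(\deg q)/k$, whose classes add up to $0$. So, for $x\in X_q$,
$$\sum_{x'\in X_q,\ x'\ne x}x\cdot x'=2(g+k-1)\deg x.\eqno(2)$$
For a map $\pi:C\to A$ and $w\in A^\circ$, the projection formula reads
$$\sum_{\pi(x')=w}x\cdot x'=\pi(x)\cdot w.\eqno(3)$$
On $\P^1$ we have $q\cdot r=\deg q+\deg r$.

Finally we attach lattices to $f$. Give $\Q^{(C^\circ)}$ the scalar product $(\ ,\ )$ for which the basis $(e_x)$ is orthonormal, and call $(v,v)$ the {\it norm} of $v$. Let $V_q$ be the space of vectors supported on $X_q$ with sum zero, and $V=\bigoplus_q V_q$. The lattice $\Lambda$ of integral vectors of $V$ is generated by the {\it roots} $e_x-e_{x'}$, where $f(x)=f(x')$. Its dual $\Lambda^*\subset V$ is generated by the projections $\bar e_x$ of the $e_x$, and is the group of divisors supported on $C^\circ$ modulo fibres. Norms in $\Lambda^*$ lie in $\frac1k\Z$, and the least nonzero one is $1-1/k$.

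Let $\cl:V\to E(C)$ be the linear map sending $\bar e_x$ to $[x]$. For $v\in V$, let $\omega_q(v)$ be the difference between the largest and smallest coordinates of $v$ on $X_q$. The {\it length} of $v$ is $|v|=\sum_q\omega_q(v)$. It satisfies the triangle inequality. For a second map $f':C'\to\P^1$ we use the same notation with primes.

\subsection{The constructions}

Transposing a correspondence dualizes the homomorphism it induces ([2], 11.5). So a correspondence $\Gamma$ induces an $n$-isogeny as soon as $\Gamma^t\Gamma(x)-nx$ and $\Gamma\Gamma^t(y)-ny$ are sums of fibres of maps to $\P^1$.

In $(P_n)$ the incidence matrix is invertible, so the monodromy is transitive on lines and $C'$ is connected. Each of the two differences above is one fibre.

In $(H_m)$, label $\pm\epsilon_1,\ldots,\pm\epsilon_m$ the points of $C$ over a general fibre of $h$. The lifts are the vertices $\pm\epsilon_1\pm\cdots\pm\epsilon_m$ of a square or a cube, and fall into two parity classes. The monodromy around a point $u$ exchanges these classes if and only if $h^{-1}(u)$ contains an odd number of points of $W$. Since $g\ge4$, some unramified fibre of $h$ contains two points of $W$. So the monodromy group contains one change of two signs, and by transitivity it contains all of them.

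If $m=3$, every fibre of $h$ meets $W$ in an even number of points. The two parity classes then give two components, exchanged by the hyperelliptic involution, and $C'\to\P^1$ is an indecomposable map of degree $4$. If $m=2$, exactly two fibres meet $W$ in an odd number of points. The curve of lifts is then irreducible, and the curve of parity classes is rational. In both cases the parity classes are the fibres of a map $f':C'\to\P^1$ of degree $2^{m-1}$. One reads off from the square or the cube that $\Gamma^t\Gamma(x)-2x$ is a sum of $m-1$ hyperelliptic fibres, and that $\Gamma\Gamma^t(y)-2y$ is a fibre of $f'$.

Let $w_1,w_2$ be Weierstrass points paired over $u$. If $h$ is unramified over $u$, they are the limits of $\epsilon_1$ and $\epsilon_2$, say. Now $\Gamma(\epsilon_1)-\Gamma(\epsilon_2)$ is the difference of two vertices exchanged by the monodromy around $u$, so $\Gamma(w_1)=\Gamma(w_2)$. If $h$ is ramified over $u$, then $m=3$ and the monodromy is a $4$-cycle on the vertices, which gives the same conclusion. The classes $w_1-w_2$ generate a group of order $2^g$, which is therefore the whole kernel.

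\subsection{Three lemmas}

Let $N\geq 1$. Call two distinct points $x,x'$ of $X_q$ {\it adjacent} if $x\cdot x'\ge(g/N)\deg q$. We say that $f$ is {\it $N$-connected} if $k\le N$ and the resulting graph on $X_q$ is connected. This does not depend on $q$, and remains true when $N$ increases.

\medskip

\ni
{\sc Lemma 1.-} {\it Let $N_0\geq1$. Suppose that, for every factorization $C\stackrel{\pi}{\to}A\to\P^1$ of $f$ whose second map has degree $\ge2$, the genus of $A$ is at least $g/N_0$. Then $f$ is $N_0k^2$-connected. In particular an indecomposable map is $k^2$-connected.}

\medskip

The stabilizer of $q$ permutes the components of the graph. They are therefore the fibres of $\pi$ in a factorization whose second map has degree $r$, the number of components. If $r\ge2$, formula (3), and formula (2) for $A$, give
$$\sum_{x'\in X_q,\ \pi(x')\ne\pi(x)}x\cdot x'=\frac{2(g(A)+r-1)}{r}\deg q\ \ge\ \frac{g\deg q}{N_0k}.$$
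So $x$ is adjacent to a point of another component, which is absurd.

\medskip

\ni
{\sc Lemma 2.-} {\it Suppose that $f$ is $N$-connected. If $v\in\Lambda^*$ and $|v|\le g/(4N^2)$, then
$$\|\cl v\|^2\ge\frac g{4N}\sum_q\omega_q(v)\deg q.$$
In particular $\cl v=0$ implies $v=0$.}

\medskip

Represent $v$ by $\sum D_q$, where $D_q=\sum_{x\in X_q}a_xx$ has smallest coefficient $0$ and largest coefficient $\omega_q$. Since $\sum_{x\in X_q}[x]=0$, formula (1) gives
$$\|[D_q]\|^2=\sum_{\{x,x'\}\subset X_q}(a_x-a_{x'})^2\Big(\frac{x\cdot x'}2-\frac{\deg q}k\Big)
\ \ge\ \Big(\frac{g\,\omega_q}{2N}-k\omega_q^2\Big)\deg q.$$
For the inequality, follow a path of adjacent points from a smallest to a largest coefficient. For $q\ne r$, (1) and (3) give
$$\langle[D_q],[D_r]\rangle\ge-\frac k2\,\omega_q\omega_r(\deg q+\deg r).$$
Adding up, we get $\|\cl v\|^2\ge\big(g/(2N)-k|v|\big)\sum\omega_q\deg q$.

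\medskip

\ni
{\sc Lemma 3.-} {\it Let $z:B\to J(C)$ vanish on a subscheme of length $\mu$, and let $j\ge0$ be an integer with $jk\le g-1$. If $\|z\|^2<(j+1)\mu$, then $z+jF$ is the class of an effective divisor over $\C(B)$.}

\medskip

If not, there is a point $b$ with $h^0(z(b)+jF)=0$. Add general points to $jF$ to get a divisor $L$ of degree $g-1$ with $h^0(z(b)+L)=0$. The theta divisor $\Theta_L=\{\xi:h^0(\xi+L)>0\}$ does not contain $z(B)$. By Riemann's singularity theorem, its multiplicity at $0$ is $h^0(L)\ge j+1$. Hence $\|z\|^2\ge(j+1)\mu$.

\subsection{From isogenies to lattices}

Both theorems will be deduced from the following statement.

\medskip

\ni
{\sc Proposition.-} {\it There is an absolute constant $c_0$ with the following property. Let $f:C\to\P^1$ be indecomposable of degree $k\geq2$, let $\ph:J(C)\to J(C')$ be an $n$-isogeny, and suppose $g\ge(nk)^{c_0}$. Let $f':C'\to\P^1$ have minimal degree $k'$. Then there are mutually transposed, $\G$-equivariant linear maps $M:V\to V'$ and $M^t:V'\to V$ such that
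$$\cl\circ M=\ph\circ\cl,\qquad M^tM=n,\qquad MM^t=n,\qquad M\Lambda\subset\Lambda',\qquad M^t\Lambda'\subset\Lambda.$$}

Call a quantity {\it small} if it is bounded by $(nk)^a$, where $a$ is an absolute constant. The proof involves a fixed number of such bounds, and $c_0$ is chosen so that $g$ exceeds all of them.

\medskip

\ni
1) {\it The degree $k'$ is small.}

Put $N=k^2$, so that $f$ is $N$-connected, and $j=\lfloor g/(4N^3)\rfloor$. We first find a curve $B$ and two distinct maps $y_1,y_2:B\to C'$ such that

\smallskip
-- $e=\deg y_1+\deg y_2$ is positive and small;

-- $z+jF$ is effective over $\C(B)$, where $z=\ph^\dagger(y_1-y_2)$.

\smallskip
\ni
In this step we rescale degrees so that they are the ordinary degrees on $B$.

If $\ph^\dagger(p_1-p_2)+jF$ is effective for all $p_1,p_2\in C'(\C)$, take $B=C'$, with $y_1$ the identity and $y_2$ constant. Otherwise, as in Lemma 3, some $\Theta_L$ pulls back to an effective divisor on $C'\times C'$ containing $(j+1)\Delta$. So there is an effective divisor
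$$D\equiv n(g-1)(F_1+F_2)-(j+1-n)\Delta.$$
We have $D\cdot\Delta=(j+1)(2g-2)$ and $D\cdot(F_1+F_2)\le n(2g-2)$. Hence some component $\Gamma$ of $D$, necessarily different from $\Delta$, satisfies
$$\Gamma\cdot\Delta\ge(j+1)e/n,\qquad\hbox{where }e=\Gamma\cdot(F_1+F_2).$$
Let $B$ be its normalization and $y_1,y_2$ the projections. The map $z$ vanishes on a scheme of length $\Gamma\cdot\Delta$, and
$$\|z\|^2=n\big((g-1)e+\Gamma\cdot\Delta\big)\le n(4nN^3+1)\,\Gamma\cdot\Delta<(j+1)\,\Gamma\cdot\Delta .$$
So $z+jF$ is effective by Lemma 3.

To bound $e$, let $\gamma$ and $\delta$ be the components of $\Gamma$ and $\Delta$ orthogonal to $F_1$ and $F_2$, and put $P=8nN^3$. Then $\delta^2=-2g$ and $\gamma\cdot\delta=\Gamma\cdot\Delta-e\ge ge/P$. Adjunction gives $\Gamma^2\ge-2ge$, so $-\gamma^2\le2ge+e^2/2$. By the Hodge index theorem, $g^2e^2/P^2\le4g^2e+ge^2$. As $g\ge2P^2$, we get $e\le8P^2$.

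In both cases $0<\|z\|^2\le2nge$. Take an effective divisor over $\C(B)$ in the class $z+jF$. Its non-constant part defines a nonzero $v\in\Lambda^*$ of length at most $jk\le g/(4N^2)$. Lemma 2 gives $\sum\omega_q(v)\deg q\le8nNe$. Choose $q$ with $\omega_q(v)\neq0$. All its conjugates over $\C(B)$ occur in this sum. Therefore $q$ is a function of degree at most $8nNe$ on the curve with function field $\C(B)(q)$. That curve dominates $C'$, so $k'\le8nNe$.

\medskip

\ni
2) {\it The map $f'$ is $N'$-connected for some small $N'$.}

Let $C'\stackrel{\pi}{\to}A\to\P^1$ be a factorization of $f'$ as in Lemma 1. By minimality of $k'$, we have $g(A)>0$. The homomorphism $\psi=\pi_*\ph$ satisfies $\psi\psi^\dagger=n\deg\pi$. Thus, for $x\in C^\circ$,
$$\|\psi[x]\|^2=\tfrac12{\rm Tr}(\psi^\dagger\psi\mid H_1)\deg x=n\,(\deg\pi)\,g(A)\deg x.$$
Since $\psi\ne0$ and $f$ is $N$-connected, there are adjacent points $x,x'\in X_q$ with $\psi[x-x']\ne0$. Lemma 3, applied to $J(A)$ with $j=0$, gives
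$$(g/N)\deg q\le x\cdot x'\le\|\psi[x-x']\|^2\le4nk'g(A)\deg q .$$
So Lemma 1 applies with $N_0=4nk'N$.

From now on $N$ is a small integer such that $f$ and $f'$ are both $N$-connected. The two curves now play symmetric roles. By Lemma 2, we have the following uniqueness principle.

\smallskip
\ni
(U) {\it An element of $\Lambda^*$ or $\Lambda'^*$ of small length is determined by its class.}

\medskip

\ni
3) {\it Construction of $M$.}

Now put $j=n(N+1)$. If $x,x'\in X_q$ are adjacent, (1) gives
$$\|\ph[x-x']\|^2=n\big((2g-2)\deg x+x\cdot x'\big)\le j\,(x\cdot x').$$
By Lemma 3 there is an effective divisor $D$ on $C'$, defined over $\Omega$, with
$$D\sim\ph(x-x')+jF'.\eqno(4)$$
Thus $\ph[x-x']$ is the class of an element of $\Lambda'^*$ of small length. Summing along paths, we see that the same holds for all $x,x'\in X_q$. By (U) this element is unique, and depends additively and equivariantly on $e_x-e_{x'}$. We obtain an equivariant linear map $M:V\to V'$ with $M\Lambda\subset\Lambda'^*$ and $\cl\circ M=\ph\circ\cl$.

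In the same way $\ph^\dagger$ gives a map $M':V'\to V$. If $r$ is a root, $k'Mr$ is a sum of a small number of roots. So (U) shows that $M'M=n$, and likewise $MM'=n$.

\medskip

\ni
4) {\it The maps $M$ and $M'$ are transposes.}

Say that $q$ and $q'$, or the corresponding fibres, are {\it linked} if the component $V_q\to V'_{q'}$ of $M$ is nonzero. The linked pairs are the non-constant points of a reduced curve $\Sigma\subset\P^1\times\P^1$ containing no fibre. Its degree over the first factor is the number of $q'$ linked to $q$, which is small. Its degree over the second factor is the sum of the ratios $\deg q'/\deg q$ over these $q'$. This is small too, by Lemma 2 and the bound $\|\ph[x-x']\|^2\le4ng\deg q$. So each $q'$ is linked to a small number of $q$. Therefore $M^t$ exists, and $kk'M^t$ sends roots to elements of $\Lambda$ of small length.

The numbers $kk'(M\bar e_x,e_y)$ are integers, and are invariant under $\G$. They define a divisor on $C\times C'$, which induces $kk'\ph$. Its transpose induces $kk'\ph^\dagger$. Hence $\cl\circ M^t=\ph^\dagger\circ\cl$, and $M^t=M'$ by (U).

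\medskip

\ni
5) {\it Integrality.}

First, every member $D_1$ of $|jF'|$ is a sum of fibres of $f'$. Indeed, let $u$ be a function with divisor of zeros $D_1$, whose polar divisor is $j$ times a fibre disjoint from $D_1$. The divisor $u^{-1}(\tau)$ has small degree and class zero, so it is a union of fibres of $f'$ by (U). Hence $u\in\C(f')$.

Let $x,x'\in X_q$ be adjacent, and let $D$ be as in (4). Write $D=D_0+\sum D_{q'}$, where $D_0$ is constant and $D_{q'}$ lies over $q'$. After replacing full fibres by constant ones, we may assume that all the $q'$ which occur are linked to $q$. We claim that $k'$ divides each $\deg D_{q'}$.

The reduced curve $\Sigma\cup(\P^1\times f'({\rm Supp}\,D_0))$ has small bidegree. Its first projection is therefore \'etale outside a set $S\subset\P^1(\C)$ of small cardinality. View all the points involved as morphisms from a curve $B$. At a point $b$ with $x(b)=x'(b)$, the order of contact of $x$ and $x'$ is at most the ramification index of $q$ at $b$. So each fibre of $q:B\to\P^1$ contributes at most $\deg q$ to $x\cdot x'$, and at least $g/N$ fibres contribute. We can thus choose $b$ with $x(b)=x'(b)$ and $q(b)\notin S$.

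The points $q'(b)$ are then distinct from one another and from the points of $f'({\rm Supp}\,D_0)$. By (4), $D(b)$ belongs to $|jF'|$, so it is a sum of fibres. Its part over $q'(b)$ is $D_{q'}(b)$, which proves the claim.

It follows that $M(e_x-e_{x'})\in\Lambda'$. These roots generate $\Lambda$, so $M\Lambda\subset\Lambda'$. By symmetry $M^t\Lambda'\subset\Lambda$, and the Proposition is proved.

\medskip

By duality we also have $M\Lambda^*\subset\Lambda'^*$ and $M^t\Lambda'^*\subset\Lambda^*$. For $y\in C'^\circ$,
$$(M^t\bar e_y,M^t\bar e_y)=n(1-1/k').\eqno(5)$$
This number lies in $\frac1k\Z$, so $k'$ divides $nk$. Symmetrically, $k$ divides $nk'$.

We take $c=2c_0$. In the next two subsections $n\le k$, so the Proposition applies. The arguments there do not use the indecomposability of $f$ again, so they also apply to $M^t$.

\subsection{The case where $k\ge n^2+n+1$}

We assume the hypotheses of Theorem 1 and $k\ge n^2+n+1$, and show that $\pm\ph$ is given by $(P_n)$. By Torelli's theorem, $n\ge2$.

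Let $y\in C'^\circ$, and let $X$ be one of the fibres $X_q$. The component of $M^t\bar e_y$ on $X$ is the projection of a unique integral vector $(R(x,y))_{x\in X}$ whose sum $s(X,y)$ lies in $(-k/2,k/2]$. The matrix $R$ is invariant under $\G$, and its rows and columns have finite support. Write $R_x$ for its rows. For $x,x'\in X$ we have $R_x-R_{x'}=M(e_x-e_{x'})$, which has norm $2n$ if $x\neq x'$. By transitivity all the rows have the same norm. So there is an integer $\lambda$ such that
$$(R_x,R_x)=n+\lambda,\qquad (R_x,R_{x'})=\lambda\quad(x\ne x'\hbox{ in }X).$$
The vector $u_X=\sum_{x\in X}R_x$ has coordinates $s(X,y)$ and norm $k(n+k\lambda)$. Since $k>n$, it follows that $\lambda\ge0$.

Put $s=s(X,y)$. By (5),
$$|s|-s^2/k\ \le\ \sum_{x\in X}R(x,y)^2-s^2/k\ <\ n.$$
This implies $|s|\le n+1$. Otherwise $k\ge2n+4$, and since $t-t^2/k$ increases on $[0,k/2]$, we would get $2k<(n+2)^2$. That contradicts $k\ge2n+4$ if $n=2$, and $k\ge n^2+n+1$ if $n\ge3$.

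\medskip

\ni
1) {\it Suppose $\lambda\ge1$.} We have
$$n+k\lambda=(R_x,u_X)\le(n+1)\sum_y|R(x,y)|\le(n+1)(n+\lambda),$$
so $k\le n^2/\lambda+n+1$. Hence $\lambda=1$, $k=n^2+n+1$, and equality holds throughout. Every column which is nonzero on $X$ is therefore, up to sign, the characteristic function of a set $L_y\subset X$ of $n+1$ points. Since $\lambda=1$, two points lie in exactly one $L_y$. These sets are thus the lines of a projective plane of order $n$.

Each such component of $M^t\bar e_y$ has norm $n(1-1/k)>n/2$. By (5), a given $y$ occurs for exactly one $X$, and $k'=k$. Let $Y$ be a fibre of $f'$ containing a point which occurs for $X$. Since $R_x-R_{x'}\in V'$, the sum $\sum_{y\in Y}R(x,y)$ is constant on $X$. The incidence matrix of the plane is invertible, so the only combinations of lines which are constant are the multiples of the sum of all lines. Hence $Y$ is the set of all lines of $X$, and they all carry the same sign.

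The bijection $X\mapsto Y$ is equivariant, so it comes from an automorphism of $\P^1$. Thus $C'$ is the curve of lines, and $\pm\ph$ is induced by incidence.

\medskip

\ni
2) {\it Suppose $\lambda=0$.} We shall reach a contradiction. We have $R_x=M\bar e_x+u_X/k$. Both $M\bar e_x$ and the projection of $R_x$ to $V'$ lie in $\Lambda'^*$, so the projection of $u_X/k$ does too. Its norm is at most $n/k<1/2$, so it vanishes. Thus $u_X$ is orthogonal to $V'$.

If $x$ and $x'$ lie in different fibres $X$ and $X'$, the integer $(R_x,R_{x'})$ is therefore equal to $(u_X,u_{X'})/k^2$. Its absolute value is at most $n/k$, so it is zero. Hence all the rows of $R$ are orthogonal, of norm $n$. By Bessel's inequality, the columns have norm at most $n$. We claim that all the nonzero entries of $R$ have the same sign.

Suppose first that $n$ is prime. By transitivity, the rows have a common sum $\rho$ and the columns a common sum $\rho'$. The relation $RR^t=n$ gives $\rho\rho'=n$, so one of these sums is $\pm n$. An integral vector of norm at most $n$ and sum $\pm n$ has entries of one sign only. The claim follows by transitivity.

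Suppose next that $\End J(C)=\Z$. The support of $R$ is a union of irreducible curves in $C\times C'$, of degree at most $n$ over each factor. The group $\Hom(J(C),J(C'))$ has rank one, so each of these curves induces $a$ times a generator, for some integer $a$. The triangle inequality in $E(C')$ gives $|a|\le n^2$. If there were two such curves, a nontrivial combination of them with small coefficients would induce zero. By (U), its rows would be constant on the fibres of $f'$. But these rows are nonzero and have at most $n$ nonzero entries, whereas $k'\ge k/n>n$. So $R$ is a multiple of a single curve, and the claim holds again.

Orthogonal rows with entries of one sign have disjoint supports. The support of $R$ is therefore the graph of a morphism $C'\to C$. The two curves have the same genus $g\geq2$, so this is an isomorphism. Each row then has a single nonzero entry, so $n$ is a square. This contradicts each of the two hypotheses.

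\medskip

This proves Theorem 1, except for the examples, which are given in 2.7.

\subsection{The case $n=2$}

By 2.4, applied to $M$ and to $M^t$, either $\pm\ph$ is given by $(P_2)$, or $k,k'\le6$. Assume the latter. Exchanging the curves if necessary, we may suppose $k\le k'$. Since $k'$ divides $2k$, we have $k'=k$ or $k'=2k$.

A vector of norm $4$ in $\Lambda'$ has all its coordinates in $\{0,\pm1\}$. So two coordinates of $M^t\bar e_y$ on the same fibre differ by $0$ or $\pm1$. Each nonzero component of this vector is thus the projection of the characteristic function of a set of $s$ points, with $0<s<k$, and has norm $s(k-s)/k$. Equation (5) becomes
$$\sum s(k-s)=2k-2k/k'.$$

If $k'=2k$, then $k\le3$. For $k=3$ the left side is even and the right side is $5$. So $k=2$, and the sum has three terms.

If $k'=k$, the sum equals $2(k-1)$. Each term lies between $k-1$ and $k^2/4$, and $k^2/4<2(k-1)$ for $2\leq k\le6$. So there are two terms, each with $s=1$ or $s=k-1$.

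\medskip

\ni
1) {\it The case $k=k'\ge3$ does not occur.}

By symmetry, $M\bar e_x=\varepsilon_1\bar e_{y_1}+\varepsilon_2\bar e_{y_2}$, where $\varepsilon_i=\pm1$ and $y_1,y_2$ lie in distinct fibres $Y_1,Y_2$. The image of this vector in $\Lambda'^*/\Lambda'=\bigoplus\Z/k\Z$ depends only on the fibre $X$ of $x$. Hence so do the $Y_i$ and the $\varepsilon_i$. Since roots are sent to vectors of norm $4$, the maps $x\mapsto y_i$ are bijections $X\to Y_i$.

The fibre $Y_1$ is linked to exactly one other fibre $X'$. The images under $M$ of the spaces attached to $X$ and $X'$ are orthogonal. So $X'$ is also linked to $Y_2$. Writing $\varepsilon'_1,\varepsilon'_2$ for its signs, we get
$$\varepsilon_1\varepsilon'_1\,\beta_1+\varepsilon_2\varepsilon'_2\,\beta_2=0,$$
where $\beta_1,\beta_2$ are the linear maps induced by two bijections $X\to X'$. For $k\ge3$ no $\bar e_x$ is the opposite of another, so $\beta_1\ne-\beta_2$. Hence $\varepsilon_1\varepsilon_2=-\varepsilon'_1\varepsilon'_2$. But $\varepsilon_1\varepsilon_2$ is independent of $X$ by transitivity, a contradiction.

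\medskip

\ni
2) {\it The case $k=2$.}

Here $k'=2^{m-1}$, with $m=2$ or $3$, and
$$M^t\bar e_y=\bar e_{x_1}+\cdots+\bar e_{x_m}\eqno(6)$$
for uniquely determined points $x_i$ in distinct fibres. Reducing modulo $\Lambda$, we see that the set $T(Y)=\{f(x_1),\ldots,f(x_m)\}$ depends only on the fibre $Y$ of $y$. Two points of $Y$ give lifts of $T(Y)$ which differ in exactly two places. So $Y$ is identified with a parity class of lifts of $T(Y)$.

If $m=3$, then $M^t$ maps the space attached to $Y$ onto $\bigoplus_{q\in T(Y)}V_q$. By orthogonality, distinct $Y$ give disjoint sets $T(Y)$. If $m=2$, each $q$ is linked to two fibres $Y$ and $Y'$. Orthogonality then forces $T(Y)=T(Y')$, with $Y$ and $Y'$ the two parity classes.

In both cases the sets $T(Y)$ form a $\G$-invariant partition of $(\P^1)^\circ$ into sets of $m$ points. The symmetric functions of the set containing $q$ generate a subfield of index $m$ in $\C(q)$. By L\"uroth's theorem, these sets are the fibres of a map $h:\P^1\to\P^1$ of degree $m$. The equivariant injection $y\mapsto x_1+\cdots+x_m$ identifies $C'$ with the normalization of a component of the curve of lifts. By (6), $\ph$ is induced by incidence.

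It remains to locate $W$. If $m=3$, the monodromy preserves each parity class. As in 2.1, every fibre of $h$ then contains $0$ or $2$ points of $W$, so there are $g+1$ pairs. If $m=2$, the curve of parity classes is the target of $f'$, so it is irreducible and rational. Exactly two fibres of $h$ then contain a single point of $W$, so there are $g$ pairs. Thus $\ph$ is given by $(H_m)$, and the list in Theorem 2 is complete.

\subsection{Dimension in the moduli space}

\ni
1) The constructions $(H_m)$.

The map $h$ depends on $2m+1$ parameters. Given $h$, the set $W$ depends on $g+2$ parameters if $m=2$, and on $g+1$ if $m=3$. Removing the automorphisms of the two lines leaves $g+m-1$ parameters.

For $g\geq5$ the pairs determine $h$ up to an automorphism of its target. Indeed, two inequivalent maps of prime degree $m$ send $\P^1$ birationally onto a curve of bidegree $(m,m)$, which has at most $(m-1)^2\leq4$ singular points. So the dimension is $g+m-1$.

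\medskip

\ni
2) The construction $(P_2)$.

Every nontrivial element of ${\rm PSL}_3({\bf F}_2)$, acting on the seven points, contributes at least $2$ to the ramification, and involutions contribute exactly $2$. So $f$ has at most $g+6$ branch points.

For $g$ large there is a generating sequence of $g+6$ involutions with product $1$. Take a generating set of involutions, each written twice. Add the three involutions of a Klein four-group if parity requires it, and complete the sequence with repeated pairs. By the Castelnuovo--Severi inequality, $C$ determines $f$ up to an automorphism of $\P^1$. The dimension is therefore $g+3$.

\subsection{Endomorphisms of $J(C)$}

\ni
{\sc Lemma 4.-} {\it Let $\gamma_1,\ldots,\gamma_r$ be the branch cycles of a cover $C_0\to\P^1$ of positive genus, with doubly transitive monodromy group $G$, and let $\sigma\in G$ be an involution. A cover $C\to\P^1$ with branch cycles $\gamma_1,\ldots,\gamma_r,\sigma,\sigma$ and very general branch points satisfies $\End J(C)=\Z$.}

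\medskip

Let the last two branch points come together at a very general point $t$. The stable limit is obtained from $C_0$ by identifying the points over $t$ which are exchanged by $\sigma$. Its generalized Jacobian is an extension of $J(C_0)$ by a torus. The character group $U$ of this torus is generated by the $e_x-e_{\sigma x}$, and the extension is defined by the divisor class map $U\to J(C_0)$.

The endomorphism ring of the very general Jacobian injects into that of this semi-abelian limit. An endomorphism of the limit gives, by duality, elements $\alpha\in\End J(C_0)$ and $\beta\in\End U$ with $\alpha[u]=[\beta u]$ for all $u\in U$. There are only countably many pairs $(\alpha,\beta)$ and $t$ is very general, so this relation holds identically in $t$.

Let $\widehat C$ be the Galois closure of $C_0\to\P^1$, and regard $U$ as a subgroup of $V_q$. Consider the $G$-equivariant map
$$H^0(K_{C_0})\otimes_{\Q} V_q\to H^0(K_{\widehat C}),\qquad \eta\otimes\sum a_xe_x\mapsto\sum a_x\,x^*\eta .$$
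Since $V_q$ is absolutely irreducible, its kernel is of the form $K\otimes V_q$. A form in $K$ has the same pull-back by all the $x\in X_q$, so it descends to $\P^1$ and is zero. The map is therefore injective.

Consequently $\alpha^*\otimes1=1\otimes\beta$ on $H^0(K_{C_0})\otimes U$. So $\alpha$ and $\beta$ are multiplication by the same integer. There is no nonzero homomorphism from $J(C_0)$ to a torus, so the endomorphism is that integer. This proves the lemma.

\medskip

Let $n$ be a prime power. The group ${\rm PSL}_3({\bf F}_n)$ is simple, hence generated by involutions, and it is doubly transitive on the points of the plane. Lemma 4 gives curves of arbitrarily large genus to which $(P_n)$ applies, with $f$ indecomposable and $\End J(C)=\Z$. For $n=2$ it applies to the family of dimension $g+3$ found in 2.6.

For these curves $C'\not\simeq C$. An isomorphism would respect the maps $f$ and $f'$, which are unique. It would lie over an automorphism of $\P^1$ preserving a general branch set, that is, over the identity. The stabilizers of a point and of a line would then be conjugate, and they are not. This completes the proof of Theorem 1.

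Finally take $G=S_4$, with branch cycles $(12),(12),(23),(23)$ followed by $g+1$ double transpositions with product $1$, the last two being equal. We get a family of dimension $g+2$ of tetragonal curves $C'$ of genus $g$, and Lemma 4 applies to it. The partitions of a fibre into two pairs form a triple cover of $\P^1$ with four simple branch points, which is rational. The pairs themselves form a double cover $C$ of this rational curve, branched at two points over each of the remaining $g+1$ branch points. Sending a point of a fibre to the three pairs containing it shows that $C'$ is obtained from $C$ by $(H_3)$. So $J(C)$ is isogenous to $J(C')$, and $\End J(C)=\Z$ for the very general member. This completes the proof of Theorem 2.

\bigskip

{\sc References}

\medskip

[1] F. Bardelli and G. P. Pirola. {\it Curves of genus $g$ lying on a $g$-dimensional Jacobian variety}. Invent. Math. 95, 1989, 263--276.

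\medskip

[2] C. Birkenhake and H. Lange. {\it Complex abelian varieties}. Second edition, Springer, 2004.

\medskip

[3] M. Deza. {\it Une propri\'et\'e extr\'emale des plans projectifs finis dans une classe de codes \'equidistants}. Discrete Math. 6, 1973, 343--352.

\medskip

[4] R. Donagi and R. Livn\'e. {\it The arithmetic-geometric mean and isogenies for curves of higher genus}. arXiv:alg-geom/9712027.

\medskip

[5] A. Kouvidakis. {\it Divisors on symmetric products of curves}. Trans. Amer. Math. Soc. 337, 1993, 117--128.

\medskip

[6] R. Lazarsfeld. {\it Lengths of periods and Seshadri constants of abelian varieties}. Math. Res. Lett. 3, 1996, 439--447.

\medskip

[7] V. Marcucci, J. C. Naranjo and G. P. Pirola. {\it Isogenies of Jacobians}. arXiv:1405.2545.

\medskip

[8] J.-F. Mestre. {\it Couples de jacobiennes isog\`enes de courbes hyperelliptiques de genre arbitraire}. arXiv:0902.3470.

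\medskip

[9] J. C. Naranjo and G. P. Pirola. {\it Hyperelliptic Jacobians and isogenies}. arXiv:1705.10154.

\medskip

[10] S. Recillas. {\it Jacobians of curves with $g^1_4$'s are the Prym's of trigonal curves}. Bol. Soc. Mat. Mexicana 19, 1974, 9--13.

\medskip

[11] B. Smith. {\it Isogenies and the discrete logarithm problem in Jacobians of genus 3 hyperelliptic curves}. arXiv:0806.2995.

\medskip

[12] B. Smith. {\it Families of explicitly isogenous Jacobians of variable-separated curves}. arXiv:1009.1610.

\medskip

[13] T. Sunada. {\it Riemannian coverings and isospectral manifolds}. Ann. of Math. 121, 1985, 169--186.

\end{document}
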